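# The $p$-adic Beilinson formula for totally real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $p$-adic analogue of Borel's theorem conjectured by Besser, Buckingham, de Jeu and Roblot. For every totally real field $F$, every odd $n\ge 3$ and every prime $p$, the value at $n$ of the Deligne–Ribet $p$-adic zeta function is, up to the Euler factor at $p$, the syntomic regulator of $K_{2n-1}(F)$ times the same rational number that occurs in Borel's theorem. As a consequence, for $p$ odd, the $p$-part of the Bloch–Kato Tamagawa number conjecture for $\zeta_F(n)$ holds for all but finitely many odd $n\geq 3$.

## 1. Introduction

Let $F$ be a totally real field of degree $g$ with ring of integers $\mathcal O$. Let $n\ge3$ be odd and let $p$ be a prime. Put $E_p(s)=\prod_{\mathfrak p\mid p}(1-\mathrm N\mathfrak p^{-s})$. The value at $n$ of the $p$-adic zeta function [CN, DR], usually written $L_p(n,\omega_p^{1-n},F)$, is
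$$\zeta_{F,p}(n)=\lim_{j\to\infty}E_p(-k_j)\,\zeta_F(-k_j),\qquad k_j=(p-1)p^j-n. \tag{1.1}$$

The space $K_{2n-1}(F)\otimes\mathbb Q$ has dimension $g$. Choose a basis $\xi_1,\dots,\xi_g$ of it and a $\mathbb Q$-basis $a_1,\dots,a_g$ of $F$. Let $\mathrm{reg}_\infty$ be Beilinson's regulator and $\mathrm{reg}_p$ the syntomic regulator, normalized as in [BBJR]. For $v\in\{\infty,p\}$ put
$$\mathrm{Reg}_v=\frac{\det(\mathrm{reg}_v(\tau_i\xi_j))}{\det(\tau_ia_j)},$$
where the $\tau_i$ are the embeddings of $F$ into $\mathbb R$, respectively $\overline{\mathbb Q}_p$. Borel's theorem [Bo], together with the comparison of regulators [Bu], says that
$$\zeta_F(n)=q(F,n)\,\mathrm{Reg}_\infty\qquad\text{with } q(F,n)\in\mathbb Q^\times .$$

**Theorem A.** *For every totally real field $F$, every odd $n\geq 3$ and every prime $p$,*
$$\zeta_{F,p}(n)=q(F,n)\,E_p(n)\,\mathrm{Reg}_p .$$

This is parts (1) and (2) of [BBJR, Conjecture 2.17], a case of Perrin-Riou's $p$-adic Beilinson conjecture [PR]. The prime $p$ may be $2$ and may ramify in $F$. We assume neither Leopoldt's conjecture nor the nonvanishing of any $p$-adic regulator.

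**Corollary B.** *Let $F$ be totally real and $p$ odd. The $p$-part of the Tamagawa number conjecture for $h^0(\operatorname{Spec}F)(n)$ holds for all but finitely many odd $n\ge3$. It holds for all odd $n\geq3$ if Schneider's conjecture is true.*

**Previous results.** For $F$ abelian over $\mathbb Q$, Theorem A is proved in [BBJR], building on Coleman [Cole]; see also Gros [Gro]. That proof uses cyclotomic elements. For non-abelian $F$ there was numerical evidence [BBJR] but, to my knowledge, no general theorem. The analogue for $n=1$ is Colmez's residue formula [Colm]. The Tamagawa number conjecture at these noncritical values was known for abelian fields [BG, HK1]. For other fields, Nickel [Ni] proved a result conditional on the $p$-adic Beilinson conjecture.

We do not prove that $\zeta_{F,p}(n)\neq0$, which is part (3) of the conjecture in [BBJR]. We also do not treat general Artin characters.

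**Method.** Bannai, Bekki, Hagihara, Ohshita, Yamada and Yamamoto [BBHOYY] propose to approach Beilinson's conjecture for totally real fields, and its syntomic analogue, through a polylogarithm on the torus $\mathrm{Hom}(\mathfrak a,\mathbb G_m)$ that is equivariant for the units; see also [BHYY]. Their link with $K$-theory requires a conjectural plectic formalism. We replace the ideal $\mathfrak a$ by a module of rank $n$, and the units by $GL_n$. The Borel classes of $GL_n$ then provide the link with $K$-theory, and no plectic theory is needed.

We construct two cohomology classes $\mathrm{Pol}_p$ and $\mathrm{Pol}_\infty$ with the following properties.

- The coboundary of $\mathrm{Pol}_v$ is an explicit multiple of the product of the $g$ regulator classes at $v$.
- Their constant terms are $\zeta_{F,p}(n)$ and $\zeta_F(n)$ times one and the same rational class.

A homological version of Siegel's mean value theorem (Proposition 3.1) shows that the constant terms determine the coboundary.

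The class of §4 is a version of the Eisenstein class of Sczech and Nori and of the Shintani class; compare [BKL, CDG]. The smoothing at an auxiliary prime goes back to Cassou-Noguès. The construction by transgression follows ideas of [BL, BCG].

## 2. The regulator classes

### 2.1. Notation

Fix a prime ideal $\mathfrak q=(\lambda)$ not dividing $p$, with $\lambda$ totally positive. Put
$$R=\mathcal O[1/\lambda],\quad V=F^n,\quad d=gn,\quad m=g(2n-1),\quad G=\{\gamma\in GL_n(R):\det\gamma\gg0\}.$$
The number $m-d=d-g$ is even, so classes of this degree commute with all others.

Group cohomology is that of discrete groups, and $\Pi^*$ is the algebraic dual of $\Pi$ with values in the coefficient field in use. Closed invariant forms define group cohomology classes through the hypercohomology of the de Rham complex. We use this one convention both at $p$ and at $\infty$.

Order the real embeddings and give $V_{\mathbb R}=\prod_\tau V_\tau$ the product orientation. Let $dx$ be the positive volume form for which $\mathcal O^n$ has covolume $1$. Let $X=\prod X_\tau$ be the space of tuples $Q=(Q_\tau)$ of positive definite quadratic forms on the $V_\tau$. Rescaling retracts $X$ onto $X^1=\{\det Q_\tau=1\text{ for all }\tau\}$, and $G$ acts on $X^1$ through this retraction. Put $D=\dim X^1$. Let $\mathrm{vol}$ be the invariant volume form of $X^1$, also viewed as a form on $X$.

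Let $\mathcal S$ be the space of locally constant, compactly supported functions $V_{\mathfrak q}\to\mathbb Q$. Let $\mathcal S_0$ consist of those with integral zero. For an $F$-line $\ell\subset V$, let $\mathcal S_\ell\subset \mathcal S_0$ consist of those whose integral over every coset of $\ell_{\mathfrak q}$ is zero. Put
$$M=\mathcal S^{\mathcal O_{\mathfrak q}^\times}\otimes(dx)^{-1},$$
and define $M_0$ and $M_\ell$ likewise. By the product formula, $M$ is the restriction to $G$ of a smooth representation of $GL_n(F_{\mathfrak q})$. Integration, with $\mathcal O_{\mathfrak q}^n$ of mass $1$, gives an equivariant exact sequence $0\to M_0\to M\to\mathbb Q\to0$. Its connecting map is
$$\partial:H^{j-1}(G,M_0^*)\longrightarrow H^j(G).$$

### 2.2. The classes $B_p$ and $B_\infty$

Let
$$Y_n=\{(x,y)\in\mathbb A^n\times(\mathbb A^n)^*:y(x)=1\}=GL_n/GL_{n-1},$$
and let $\omega_n$ be a $GL_n$-invariant volume form on $Y_n$ defined over $\mathbb Q$. Its pullback to $GL_n$ defines a class $b\in H^{2n-1}(\mathfrak{gl}_n,\mathbb Q)$. The map $GL_n(\mathbb C)\to Y_n(\mathbb C)$ is homotopy equivalent to $U(n)\to S^{2n-1}$, so $b$ is a nonzero primitive class. It extends uniquely to a primitive class of $\mathfrak{gl}_j$ for each $j\geq n$.

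On $Y=\mathrm{Res}_{F/\mathbb Q}Y_n$ consider the $m$-form
$$\omega=\det(\tau_ia_j)^{-1}\,\tau_1^*\omega_n\wedge\dots\wedge\tau_g^*\omega_n .$$
It does not depend on the order of the $\tau_i$, and it is defined over $\mathbb Q$.

*The real class.* Since $n$ is odd, a unique multiple $b_\infty$ of the invariant form $\mathrm{tr}\big((Q^{-1}dQ)^{2n-1}\big)$ pulls back to the Lie algebra class $b$. Let $B_\infty\in H^m(G,\mathbb R)$ be the class of
$$\omega_X=\det(\tau_ia_j)^{-1}\,\tau_1^*b_\infty\wedge\dots\wedge\tau_g^*b_\infty .$$
This is a nonzero invariant form pulled back from $X^1$.

*The $p$-adic class.* Suppose a group acts on a compact $p$-adic manifold $Z$ and preserves a $\mathbb Q$-valued measure. The locally analytic de Rham complex $\Omega^\bullet(Z)$ resolves the locally constant functions. The measure therefore gives a morphism
$$\rho_Z:\Omega^\bullet(Z)\to\mathbb Q_p$$
in the equivariant derived category. Put $\mathcal O_p=\mathcal O\otimes\mathbb Z_p$, and give $Y(\mathbb Z_p)$ its $GL_n(\mathcal O_p)$-invariant probability measure. Define
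$$B_p=\rho_{Y(\mathbb Z_p)}(\omega)\in H^m(G,\mathbb Q_p).$$

The same construction applies to closed left-invariant forms on $GL_n(\mathcal O_p)$, or on $GL_j(\mathcal O_{F'})$ for a $p$-adic field $F'$ (with coefficients in $F'$). Pulling back along the orbit map shows that $B_p$ arises in this way.

Restriction to an open subgroup is injective on cohomology. On a small open subgroup, which is a polydisc, we may compute with rigid analytic forms, and these resolve the constants. Hence the construction depends only on the Lie algebra class, and it is functorial and multiplicative.

Taking successive primitives gives an analytic cocycle. Its antisymmetrized derivative at the identity is the original form, up to a sign depending only on the degree. Up to that sign, the construction is therefore the inverse of Lazard's isomorphism as described in [HK2]. Let $b_p$ be the class obtained from $b$.

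The classes $b_v$ are stable and primitive, so they define regulators $r_v$ on $K_{2n-1}$. Define $\mathcal R_v$ in the same way as $\mathrm{Reg}_v$, with $r_v$ in place of $\mathrm{reg}_v$. By [Bo], $\mathcal R_\infty\ne0$.

**Lemma 2.1.** *There is $\beta\in H^m(G,\mathbb Q)$ with $B_\infty=\mathcal R_\infty\beta$ and $B_p=\mathcal R_p\beta$.*

*Proof.* The primitive classes in $H^{2n-1}(GL(R),\mathbb Q)$ are dual to $K_{2n-1}(R)\otimes\mathbb Q=K_{2n-1}(F)\otimes\mathbb Q$. Let $(\beta_j)$ be the basis dual to $(\xi_j)$. Then $\tau_i^*b_v=\sum_jr_v(\tau_i\xi_j)\beta_j$. These classes have odd degree, so $\beta=\beta_1\cup\dots\cup\beta_g$ has the required property. ∎

## 3. Constant terms determine the coboundary

A *flag* $\sigma$ is a chain, possibly empty, of proper nonzero $F$-subspaces of $V$. Let $P\subset G$ be its stabilizer. Let $U\subset P$ be the unipotent radical, $\mathfrak u$ its Lie algebra over $\mathbb Q$, and $u=\dim_{\mathbb Q}\mathfrak u$. The group $U$ is an increasing union of lattices in $U_{\mathbb R}$.

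Let $\Pi$ be a $\mathbb Q[P]$-module in which every vector is fixed by a lattice of $U$. Then $H_j(U,\Pi)=0$ for $j>u$, and
$$H_u(U,\Pi)=\mathcal J_\sigma(\Pi):=\Pi_U\otimes\det\mathfrak u .$$
The functor $\mathcal J_\sigma$ is exact. The Hochschild–Serre spectral sequence has an edge map
$$H^j(P,\Pi^*)\to H^{j-u}(P/U,\mathcal J_\sigma(\Pi)^*),$$
which is linear over classes inflated from $P/U$. For a line $\ell$, the *constant term* is the composite
$$\mathrm{CT}_\ell:H^j(G,M_0^*)\to H^j(P,M_\ell^*)\to H^{j-u}(P/U,\mathcal J_\ell(M_\ell)^*).$$

Every flag splits $R^n$ as a direct sum. Multiplication by $\lambda$ on one summand is central in $P/U$. For a line $\ell$, multiplication by $\lambda$ on $\ell$ acts on $H_j(U,\mathbb Q)$, $j>0$, with eigenvalues that are non-unit algebraic integers. A central element acts trivially on group cohomology, so
$$H^*(P,\mathbb Q)=H^*(P/U,\mathbb Q). \tag{3.1}$$

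**Proposition 3.1.** *Take complex coefficients. Let $\Xi\in H^{m-1}(G,M_0^*)$ satisfy $\mathrm{CT}_\ell(\Xi)=0$ for every line $\ell$. If $\partial\Xi=cB_\infty$ with $c\in\mathbb C$, then $c=0$.*

*Proof.* Take the cup product with the class of the Hodge dual of $\omega_X$ on $X^1$. By (3.1), the constant terms still vanish. After rescaling, we may therefore assume that $\Xi\in H^{D-1}(G,M_0^*)$ and $\partial\Xi=c[\mathrm{vol}]$.

**Step 1: only lines contribute.** Call a $P/U$-module *negligible* if its dual has zero cohomology. This is the case if a central element acts by a scalar other than $1$.

Let $\sigma$ be a nonempty flag $0=V_0\subset\dots\subset V_s=V$, and put $n_i=\dim V_i/V_{i-1}$. Let $t_i$ be multiplication by $\lambda$ on the $i$-th summand. Then $t_1$ acts on $\det\mathfrak u$ by $\mathrm N\lambda^{n_1(n-n_1)}$. So $\mathcal J_\sigma(\mathbb C)$ is negligible.

The strata $V_1$ and $V_i\smallsetminus V_{i-1}$ ($i\geq2$) of $V_{\mathfrak q}$ give a filtration of $\mathcal J_\sigma(M)$.

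- For $i\ge2$, taking $U$-coinvariants amounts to integrating over the cosets of $V_{i-1}$. On this piece $t_1$ acts by $\mathrm N\lambda^{-n_1+n_1+n_1(n-n_1)}\ne1$. The three terms of the exponent come from the integration, from $(dx)^{-1}$ and from $\det\mathfrak u$.
- On the piece coming from $V_1$, the element $t_s$ acts by $\mathrm N\lambda^{n_s-n_s(n-n_s)}$. This equals $1$ only if $\sigma$ consists of a single line.

Thus $\mathcal J_\sigma(M)$ and $\mathcal J_\sigma(M_0)$ are negligible unless $\sigma$ is a single line $\ell$. In that case $t_1$ acts on $\mathcal J_\ell(M_0/M_\ell)$ by $\mathrm N\lambda^{n-1}$. So the hypothesis implies that $\Xi$ already maps to zero in the cohomology of $\mathcal J_\ell(M_0)^*$.

**Step 2: a complex of differential forms.** Call a representation of $GL_n(F_{\mathfrak q})$ *basic* if it is a direct sum of representations $\mathbb C[GL_n(F_{\mathfrak q})/\mathcal K]$ with $\mathcal K$ compact open. Basic representations are projective among smooth ones, and every smooth representation has a basic resolution.

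For basic $\Pi$, put $A_\sigma(\Pi)=\mathrm{Hom}_P(\Pi,\Omega^\bullet(X))$. This is a product of de Rham complexes of arithmetic quotients of $X$, so it computes $H^*(P,\Pi^*)$. Integration over compact quotients of $U_{\mathbb R}$ maps it onto
$$\bar A_\sigma(\Pi)=\mathrm{Hom}_{P/U}\big(\mathcal J_\sigma(\Pi),\Omega^\bullet(U_{\mathbb R}\backslash X)\big)[-u],$$
and this map induces the edge map. By Fubini's theorem, the restriction $A_\sigma\to A_{\sigma'}$ for $\sigma\subset\sigma'$ descends to $\bar A_\sigma\to\bar A_{\sigma'}$.

Let $A(\Pi)$ be the complex of $G$-equivariant families $(\alpha_\sigma)$ with $\alpha_\sigma\in A_\sigma(\Pi)[-|\sigma|]$. We regard $\alpha_\sigma$ as alternating in the members of $\sigma$. The differential is
$$(\mathbf d\alpha)_\sigma=(-1)^{|\sigma|}d\alpha_\sigma+(\check\delta\alpha)_\sigma,\qquad(\check\delta\alpha)_{W_1\dots W_r}=\sum_i(-1)^{i-1}\alpha_{W_1\dots\widehat{W_i}\dots W_r}.$$
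Let $\bar A(\Pi)$ be the corresponding quotient. Extend both functors to all smooth representations by means of basic resolutions.

By Step 1, $H^*(\bar A(\mathbb C))=H^*(G,\mathbb C)$, and $\Xi$ lifts to $H^{D-1}(\bar A(M_0))$. The long exact sequence then shows that $c[\mathrm{vol}]$ maps to zero in $H^D(\bar A(M))$.

Put $\Pi_0=\mathbb C[GL_n(F_{\mathfrak q})/GL_n(\mathcal O_{\mathfrak q})]$. The augmentation $\Pi_0\to\mathbb C$ factors through $M$, by sending the base point to the characteristic function of $\mathcal O_{\mathfrak q}^n$. It therefore suffices to show that $[\mathrm{vol}]$ has nonzero image in $H^D(\bar A(\Pi_0))$.

**Step 3: truncation.** We use the reduction theory of Stuhler and Grayson [Gra]. For $Q\in X^1$ and an $F$-subspace $W$, put
$$\deg_QW=-\log\mathrm{covol}_Q(W\cap\mathcal O^n).$$
Then $\deg_QV$ does not depend on $Q$, and
$$\deg W+\deg W'\le\deg(W+W')+\deg(W\cap W'). \tag{3.2}$$
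For $C$ large, put $H(a)=\frac an\deg V+Ca(n-a)$ and
$$X_\emptyset=\{Q\in X^1:\deg_QW\le H(\dim W)\text{ for all }W\}.$$
This set has nonempty interior and is locally defined by finitely many of the inequalities. Fix a neat subgroup $\Gamma\subset SL_n(\mathcal O)$ of finite index. By Mahler's criterion, $\Gamma\backslash X_\emptyset$ is compact.

By (3.2) and the strict concavity of $H$, the proper nonzero subspaces for which equality holds at a point of $X_\emptyset$ form a flag. Let $X_\sigma\subset X_\emptyset$ be the set where equality holds for all members of $\sigma$.

We claim that $X_\sigma$ is stable under $U_{\mathbb R}$. Translating $Q\in X_\sigma$ by $U_{\mathbb R}$ does not change the degree of any subspace lying between $V_{i-1}$ and $V_i$. For arbitrary $W$, put $W_i=V_{i-1}+(W\cap V_i)$. After the translation, (3.2) and concavity give
$$\deg W\le\sum_i(\deg W_i-\deg V_{i-1})\le\sum_i\big(H(\dim W_i)-H(\dim V_{i-1})\big)\le H(\dim W).$$
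This proves the claim.

For $W$ of dimension $a$, consider the flow on $X^1$ that multiplies lengths by $e^{-t(n-a)}$ on $W$ and by $e^{ta}$ on $W^\perp$. It commutes with the real stabilizer of $W$, which is transitive on $X^1$, so it scales $\mathrm{vol}$ by a constant. It contracts the unipotent orbits and is an isometry on the quotient by them. A positive multiple $\nu_W$ of its generating vector field therefore satisfies $\mathcal L_{\nu_W}\mathrm{vol}=-\mathrm{vol}$.

For members $W,W'$ of a flag, of dimensions $a,a'$, these vector fields commute. Up to positive factors on its rows, the matrix $\big(\nu_W(\deg W')\big)$ is the positive definite matrix $\big(\min(a,a')(n-\max(a,a'))\big)$. Hence $X_\emptyset$ is a manifold with corners whose faces are the $X_\sigma$.

For $\sigma=(W_1,\dots,W_r)$, orient $X_\sigma$ by the form
$$\mathrm{vol}_\sigma=\iota_{\nu_{W_1}}\cdots\iota_{\nu_{W_r}}\mathrm{vol}.$$
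The principal minors of the above matrix are positive. So $X_{(W,\sigma)}$ carries the boundary orientation induced from $X_\sigma$.

**Step 4: integration.** Put $\epsilon_r=(-1)^{r(r+1)/2}$. For $\alpha\in A^D(\Pi_0)$, evaluate each $\alpha_\sigma$ at the base point of $\Pi_0$ and set
$$I(\alpha)=\sum_{\sigma\bmod\Gamma}\epsilon_{|\sigma|}\int_{\Gamma_\sigma\backslash X_\sigma}\alpha_\sigma .$$
By Stokes' theorem, $I$ vanishes on coboundaries. Since the faces are $U_{\mathbb R}$-stable, $I$ factors through $\bar A(\Pi_0)$.

Cartan's formula gives $d\,\mathrm{vol}_\sigma=-(\check\delta\,\mathrm{vol})_\sigma$. So $(\epsilon_{|\sigma|}\mathrm{vol}_\sigma)_\sigma$ is a cocycle, and it represents $[\mathrm{vol}]$ in $H^D(\bar A(\mathbb C))$. The value of $I$ on its image is
$$\sum_\sigma\int_{\Gamma_\sigma\backslash X_\sigma}\mathrm{vol}_\sigma>0 .\qquad\blacksquare$$

## 4. The Eisenstein class

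Let $\mathfrak a$ be a fractional ideal prime to $p\mathfrak q$. Put $\Lambda=\mathfrak aR^n$, so that $\Lambda_p=\mathcal O_p^n$. The constructions in §4.1 and §4.3 also apply in rank one. There $V=F$, $d=g$, and $G$ is the group $R_+^\times$ of totally positive units of $R$.

### 4.1. Definition

Let $C_\bullet$ be the complex of ordered affine simplices with vertices in $V$. It is a free resolution of $\mathbb Z$ over the translation group $\Lambda$. For a coefficient field $\mathbf k$, let $\mathcal T^\bullet\subset\mathrm{Hom}(C_\bullet,\mathbf k)$ consist of the cochains that vanish on simplices whose convex hull misses $0$. This complex computes $H^*(V_{\mathbb R},V_{\mathbb R}\smallsetminus0)$. The orientation gives a Thom class $\mathrm{th}\in\mathbb H^d(G,\mathcal T^\bullet)=\mathbf k$, which is defined over $\mathbb Z$.

Let $\mathcal F$ be a $\Lambda\rtimes G$-stable space of functions $\Lambda\to\mathbf k$, each supported on a lattice. Let $\mathcal F'$ be the subspace of functions vanishing at $0$. The complex
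$$\mathcal C(\mathcal F)=\mathrm{Hom}_\Lambda(C_\bullet\otimes\mathcal F,\mathbf k)$$
computes $H^*(\Lambda,\mathcal F^*)$. Its $G$-hypercohomology is $H^*(\Lambda\rtimes G,\mathcal F^*)$.

Let $\mathcal C'(\mathcal F)$ be the subcomplex of cochains vanishing on $C_\bullet(\{0\})\otimes\mathcal F'$. The quotient $\mathcal C/\mathcal C'$ is a resolution of $\mathcal F'^*$. We call passage to this quotient *restriction to the origin*. There is an equivariant map of complexes, given by finite sums,
$$\Sigma:\mathcal T^\bullet\to\mathcal C'(\mathcal F),\qquad\Sigma(w)(c\otimes\Phi)=\sum_{x\in\Lambda}\Phi(x)\,w(c-x).$$

Suppose that $\mathcal C(\mathcal F)$ is acyclic. Then the connecting map
$$H^{d-1}(G,\mathcal F'^*)\to\mathbb H^d(G,\mathcal C'(\mathcal F))$$
is an isomorphism. We define $\mathrm{Eis}$ to be the preimage of $-\Sigma(\mathrm{th})$. It is natural in $\mathcal F$ and in $\mathbf k$.

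We use $\mathcal F=\mathcal S_0\otimes\mathcal A$, where $\mathcal A$ is one of the following spaces of functions on $\Lambda_p$:

- $\mathcal A^{\rm pol}$, the locally polynomial functions with rational coefficients;
- $\mathcal A^{\rm an}$, the locally analytic $\mathbb Q_p$-valued functions;
- $\mathcal A^{\rm c}$, the continuous $\mathbb Q_p$-valued functions.

**Lemma 4.1.** *In all three cases,*
$$H_*(\Lambda,\mathcal S_0\otimes\mathcal A)=0\qquad\text{and}\qquad H_*(\Lambda\cap\ell,\mathcal S_\ell\otimes\mathcal A)=0 .$$
*In the continuous case, the same holds for the submodules of $p$-integral functions.*

*Proof.* Let $q_0\neq p$ be the residue characteristic of $\mathfrak q$. Adjoin the roots of unity of $q_0$-power order; this extension of scalars is faithfully flat. The Fourier transform identifies $\mathcal S_0$ with the Schwartz functions on the set of nontrivial characters of $V_{\mathfrak q}$. Partitioning this set into small compact open subsets decomposes $\mathcal S_0$ as a direct sum of $\Lambda$-modules. On each summand, some $a\in\Lambda$ acts by a root of unity $z\ne1$ of $q_0$-power order.

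Let $[a]$ denote translation on $\mathcal A$. It suffices to show that $z[a]-1$ is invertible. It divides
$$(z^{p^j}-1)+z^{p^j}([a]^{p^j}-1),$$
and the first term is a $p$-adic unit. For large $j$, the second term is nilpotent on locally polynomial functions of fixed level and degree. It has norm less than $1$ on functions with a fixed radius of analyticity. For continuous functions, argue modulo powers of $p$ and pass to the limit.

For $\mathcal S_\ell$, use the characters that are nontrivial on $\ell_{\mathfrak q}$ and take $a\in\Lambda\cap\ell$. ∎

### 4.2. The coboundary

For $\phi\in\mathcal S$, let $\mu(\phi)=\mathrm N\mathfrak a^{-n}\int\phi$. This is the density of $\phi|_\Lambda$ in $V_{\mathbb R}$ with respect to $dx$. The map
$$\mu:\mathcal S\otimes\mathcal A^{\rm an}\to\Omega^d(\Lambda_p),\qquad\phi\otimes f\mapsto\mu(\phi)f\,dx,$$
is $\Lambda\rtimes G$-equivariant, with kernel $\mathcal S_0\otimes\mathcal A^{\rm an}$. Give $\Lambda_p$ its Haar probability measure. Let $\mathrm{dR}\in H^d(\Lambda\rtimes G,\Omega^d(\Lambda_p)^*)$ be the class of the morphism
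$$\Omega^d(\Lambda_p)[-d]\to\Omega^\bullet(\Lambda_p)\xrightarrow{\ \rho\ }\mathbb Q_p .$$

The next lemma plays the role of Colmez's residue formula.

**Lemma 4.2.** *We have $\Sigma(\mathrm{th})=\mu^*\mathrm{dR}$ in $H^d(\Lambda\rtimes G,(\mathcal S\otimes\mathcal A^{\rm an})^*)$. Consequently, a cocycle representing $\mathrm{Eis}$ extends to a $G$-cochain on $(\mathcal S\otimes\mathcal A^{\rm an})'$ whose coboundary is the pullback by $\mu$ of a cocycle representing $\mathrm{dR}$.*

*Proof.* Write $\mathcal S=\varinjlim\mathbb Q[\Lambda/L]$, with $L=\lambda^j\mathfrak a\mathcal O^n$. By Shapiro's lemma,
$$H_*(\Lambda,\mathcal S\otimes\mathcal A^{\rm an})=\varinjlim H_*(L,\mathcal A^{\rm an}).$$
A basis of $L$ identifies $\Lambda_p$ with $\mathbb Z_p^d$. By Amice's theorem, $\mathcal A^{\rm an}$ consists of the Mahler series with exponentially decreasing coefficients. The $d$ difference operators act on the coefficients by shifts. Their Koszul complex therefore has homology only in degree $d$, where it consists of the constants.

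So the limit vanishes outside degree $d$ and has dimension at most one in degree $d$. By Hochschild–Serre, it suffices to check that both classes take the value $1$ on the cycle $c_L\otimes 1_L$. Here $c_L$ is a periodically triangulated fundamental parallelepiped of $L$.

For the first class, the value is $\sum_{x\in L}\mathrm{th}(c_L-x)=1$.

For the second, note that on polynomial forms $\rho$ is given by integration over simplices. Indeed, the polynomial de Rham complex resolves the constants, and both maps are the identity on constants. The value is therefore $\mu(1_L)\int_{c_L}dx=1$.

For the last assertion, choose a cochain with coboundary $\mu^*\mathrm{dR}-\Sigma(\mathrm{th})$. On $\mathcal S_0\otimes\mathcal A^{\rm an}$ its coboundary is $-\Sigma(\mathrm{th})$, so its restriction to the origin represents $\mathrm{Eis}$. Restriction to the origin kills $\Sigma(\mathrm{th})$, and the assertion follows. ∎

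### 4.3. A real formula

Fix a smooth function $h$ on $(0,\infty)$ that is $0$ near $0$ and $1$ near $\infty$. Over $X_\tau\times(V_\tau\smallsetminus0)$, consider the bundle $x^\perp\subset V_\tau$, oriented so that $\mathbb Rx\oplus x^\perp$ is positive. Give it the connection induced by the metric connection $d+\frac12Q^{-1}dQ$. Its rank is even. Let $e(x^\perp)$ be its Euler form; when $V=F$, this means $\operatorname{sgn}x$. Put
$$\vartheta=\bigwedge_\tau\tfrac12\,dh(\|x_\tau\|_{Q_\tau})\wedge e(x_\tau^\perp).$$
This is a closed invariant $d$-form on $X\times V_{\mathbb R}$. On each fibre $V_{\mathbb R}$ it has compact support in $\prod(V_\tau\smallsetminus0)$. Its integral over the fibre is $1$, by Gauss–Bonnet. Under $x\mapsto-x$ it is multiplied by $(-1)^d$.

For a function $\Phi$ supported on a lattice, define forms $\theta_t,\eta_t$ on $X$ by the following identity on $(0,\infty)\times X$:
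$$\sum_x\Phi(x)\,\vartheta(Q,-x/t)=\theta_t+dt\wedge\eta_t .$$
When the limit exists, put
$$\mathcal E(\Phi)=\lim_{T\to\infty}\int_0^T\eta_t\,dt. \tag{4.1}$$

**Lemma 4.3.** *On $(\mathcal S_0\otimes\mathcal A^{\rm pol})'$ the limit exists, and $\mathcal E$ represents $\mathrm{Eis}$ with real coefficients.*

*Proof.* For a simplex $c$, the form $\int_{y\in c}\vartheta(Q,y/t)$ on $X$ is independent of $t$ for small $t$, locally uniformly in $Q$. This is because $c$ is a cone, or empty, near $0$. The limit is an invariant cocycle representing $\mathrm{th}$.

Extend $\theta_t$ and $\eta_t$ to $X\times V_{\mathbb R}$ by using $\vartheta(Q,(y-x)/t)$. The extended forms are $\Lambda\rtimes G$-equivariant and satisfy $d\eta_t=\partial_t\theta_t$.

For small $t$, the integral $\int_c\theta_t$ gives $\Sigma(\mathrm{th})$. Also $\int_c\eta_t=0$ for small $t$, because the radial vector field is tangent to cones.

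As $t\to\infty$, both forms decrease rapidly, with all their derivatives. This follows from Poisson summation, since $\Phi$ is a sum of polynomials times nontrivial characters of a lattice.

The cochain $c\mapsto\int_0^\infty(\int_c\eta_t)\,dt$ therefore has coboundary $-\Sigma(\mathrm{th})$. Its restriction to the origin is $\mathcal E$. ∎

### 4.4. Rank one

Take $V=F$ and $\Lambda=\mathfrak bR$, with $\mathfrak b$ prime to $p\mathfrak q$. Write $R_+^\times=\Delta\times\lambda^{\mathbb Z}$, where $\Delta$ is the group of totally positive units of $\mathcal O$.

Let $M^1$ be the space of functions $\phi(a)\mathrm N(a)^{-n}$ with $\phi\in\mathcal S_0^{\mathcal O_{\mathfrak q}^\times}$. The group $\Delta$ acts trivially on it. It is free of rank one over $\mathbb Q[\lambda^{\mathbb Z}]$, with generator $\phi_1\mathrm N^{-n}$, where
$$\phi_1=1_{\mathcal O_{\mathfrak q}}-\mathrm N\mathfrak q\cdot1_{\mathfrak q\mathcal O_{\mathfrak q}}.$$
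Let $[\Delta]$ be the fundamental class of $\Delta\backslash X^1$. Evaluation on $[\Delta]\otimes\phi_1\mathrm N^{-n}$ identifies $H^{g-1}(R_+^\times,M^{1*})$ with the coefficient field.

We have two classes in this group. Let $\varepsilon_p(\mathfrak b)$ be the restriction of $\mathrm{Eis}$ to the functions $\phi\,1_{\mathcal O_p^\times}\mathrm N^{-n}$. Let $\varepsilon_\infty(\mathfrak b)$ be the class of $\mathcal E(\phi\,\mathrm N^{-n})$. This form converges and is closed by Poisson summation, since $\mathrm N^{-n}$ is homogeneous and is smooth on the support of $\vartheta$.

Let $\zeta(\mathfrak b^{-1},s)$ be the partial zeta function of the ideal class of $\mathfrak b^{-1}$. Let $\zeta^{(p)}(\mathfrak b^{-1},s)$ be the corresponding sum over ideals prime to $p$.

**Lemma 4.4.** *There is $c_F\in\mathbb Q^\times$, independent of $\mathfrak b$, such that*
$$\varepsilon_\infty(\mathfrak b)=c_F\,\mathrm N\mathfrak b^{-n}\,\zeta(\mathfrak b^{-1},n),\qquad\varepsilon_p(\mathfrak b)=c_F\,\mathrm N\mathfrak b^{-n}\lim_j\zeta^{(p)}(\mathfrak b^{-1},-k_j).$$

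*Proof.* For $\Delta$-invariant $\Phi$, unfolding gives
$$\int_{\Delta\backslash X^1}\mathcal E(\Phi)=\pm2^{-g}\lim_{T\to\infty}\sum_{a\in(\Lambda\smallsetminus0)/\Delta}\Phi(a)\operatorname{sgn}(\mathrm Na)\,w(|\mathrm Na|/T^g).$$
Here $w(s)=\int_{\prod u_\tau\ge s}\prod dh(u_\tau)$, and the sign does not depend on $\Phi$ or $\mathfrak b$. The function $w$ is smooth, equal to $1$ near $0$ and equal to $0$ near $\infty$. Put
$$c_0=\pm2^{-g}[\mathcal O^\times:\Delta],\qquad c_F=c_0(1-\mathrm N\mathfrak q^{1-n}).$$

For $\Phi=\phi_1\mathrm N^{-n}$ the series converges absolutely. Since $n$ is odd, this gives the first formula.

Now take $\Phi=\phi_11_{\mathcal O_p^\times}\mathrm N^k$ with $k>0$ odd. By Mellin inversion, the limit is the value at $s=0$ of the entire function
$$c_0\,\mathrm N\mathfrak b^{k-s}(1-\mathrm N\mathfrak q^{1+k-s})\,\zeta^{(p)}(\mathfrak b^{-1},s-k).$$
By Lemma 4.3, this value is the rational number $\mathrm{Eis}([\Delta]\otimes\Phi)$.

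If $f:\mathcal O_p^\times\to\mathbb Z_p$ is continuous and $\Delta$-invariant, then $\mathrm{Eis}([\Delta]\otimes\phi_1f)\in\mathbb Z_p$. Indeed, by the integral case of Lemma 4.1, this cycle bounds a $p$-integral chain for $\Lambda\rtimes\Delta$, and $\mathrm{th}$ is integral. So the functional is continuous in $f$. Since $\mathrm N^{k_j}\to\mathrm N^{-n}$ uniformly on $\mathcal O_p^\times$, the second formula follows. ∎

### 4.5. Restriction to a line

Return to rank $n$, and let $\ell=Fe_1$ be a line. Choose $e_1$ and a complement $V'$ so that
$$\mathcal O^n=\mathfrak ce_1\oplus(\mathcal O^n\cap V'),$$
with $\mathfrak c$ prime to $p\mathfrak q$. Identify $\ell$ with $F$ by means of $e_1$, so that $\Lambda\cap\ell=\mathfrak a\mathfrak cR$.

From now on we replace the stabilizer $P$ of $\ell$ by its subgroup acting on $\ell$ through $R_+^\times$. This subgroup has finite index, so restriction to it is injective on cohomology. Formula (3.1) remains true.

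Restricting Thom cochains to simplices in $\ell$ gives
$$\mathrm{th}_V|_\ell=e\cup\mathrm{th}_\ell\qquad\text{for a unique }e\in H^{d-g}(P,\mathbb Q).$$
By (3.1), the class $e$ is inflated from $P/U$. Let $X'\subset X$ be the set of forms for which $\ell\perp V'$, so that $X=U_{\mathbb R}\times X'$. By the definition of $\vartheta$,
$$\vartheta_V|_{X'\times\ell_{\mathbb R}}=e(V')\wedge\vartheta_\ell, \tag{4.2}$$
where $e(V')$ is the Euler form of $V'_{\mathbb R}$. Hence $e(V')$ represents $e$.

**Lemma 4.5.** *As classes for $P$ on $(\mathcal S_\ell\otimes\mathcal A^{\rm an})'$, we have*
$$\mathrm{Eis}_V=e\cup\mathrm{res}^*\mathrm{Eis}_\ell,$$
*where $\mathrm{res}$ is restriction of functions to $\ell$.*

*Proof.* The complexes $\mathcal C$ defining $\mathrm{Eis}_V$ and $\mathrm{Eis}_\ell$ both map to
$$\mathrm{Hom}_{\Lambda\cap\ell}\big(C_\bullet(\ell)\otimes\mathcal S_\ell\otimes\mathcal A^{\rm an},\mathbb Q_p\big),$$
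compatibly with restriction to the origin. This complex is acyclic by Lemma 4.1, so its connecting map is again an isomorphism. For a simplex in $\ell$, only points of $\ell$ contribute to $\Sigma$. Hence $\Sigma(\mathrm{th}_V)$ and $e\cup\Sigma(\mathrm{th}_\ell)$ have the same image. ∎

## 5. The two polylogarithm classes

The fibre $Y_x$ of $Y$ over $x$ is an affine space of dimension $m-d$. It carries the constant volume form $\omega/dx$.

For $x=ae_1\in\ell$, the unipotent group of $\ell$ acts simply transitively on $Y_x$. In coordinates adapted to $\ell\oplus V'$, write $y=(a^{-1},y')$. Then $\omega/dx$ is a nonzero rational multiple of $\mathrm N(a)^{-1}dy'$, and a unipotent element $\upsilon$ translates $y'$ by $-\upsilon/a$. For a suitable rational basis of $\det\mathfrak u$, it follows that
$$\text{the class of }\omega/dx\text{ in }H^{m-d}(U)\text{ is }\mathrm N(a)^{-n}. \tag{5.1}$$
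With this basis we get a $P/U$-equivariant map
$$\mathrm{res}:\mathcal J_\ell(M_\ell)\to M^1,\qquad\phi\mapsto\phi(ae_1)\mathrm N(a)^{-n}.$$

**Proposition 5.1.** *For $v=p,\infty$ there are classes $\mathrm{Pol}_v(\mathfrak a)\in H^{m-1}(G,M_0^*)$, with coefficients in $\mathbb Q_p$ and $\mathbb R$ respectively, such that*
$$\partial\,\mathrm{Pol}_p(\mathfrak a)=\mathrm N\mathfrak a^{-n}E_p(n)B_p,\qquad\partial\,\mathrm{Pol}_\infty(\mathfrak a)=\mathrm N\mathfrak a^{-n}B_\infty,$$
*and, for every line $\ell$,*
$$\mathrm{CT}_\ell\,\mathrm{Pol}_v(\mathfrak a)=e\cup\mathrm{res}^*\varepsilon_v(\mathfrak a\mathfrak c).$$

### 5.1. Proof at $p$

Let $Z\subset\Lambda_p$ be the set of unimodular vectors. Its Haar measure is $E_p(n)$. The projection $Y(\mathbb Z_p)\to Z$ is a trivializable affine bundle.

Consider the forms on $Y(\mathbb Z_p)$ that are divisible by $dx$ and polynomial along the fibres. By the polynomial Poincaré lemma, they form a resolution of $\Omega^d(Z)[-d]$. The invariant form $\omega$ is a cocycle in this resolution. It therefore defines a class
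$$\kappa_p\in H^{m-d}(G,\Omega^d(Z)).$$

Extension by zero gives a $G$-equivariant pairing $M\otimes\Omega^d(Z)\to(\mathcal S\otimes\mathcal A^{\rm an})'$. Define
$$\mathrm{Pol}_p(\mathfrak a)=\kappa_p\cup\mathrm{Eis}.$$

*Coboundary.* By Lemma 4.2, $\partial\,\mathrm{Pol}_p(\mathfrak a)=\mathrm N\mathfrak a^{-n}\kappa_p\cup\mathrm{dR}$. The class $\kappa_p\cup\mathrm{dR}$ is the image of $\kappa_p$ under $\rho_{\Lambda_p}$. On $\Omega^\bullet(Z)$, this morphism is $E_p(n)$ times the composite of pullback to $Y(\mathbb Z_p)$ with $\rho_{Y(\mathbb Z_p)}$. By definition, $\kappa_p$ pulls back to the class of $\omega$. Hence
$$\kappa_p\cup\mathrm{dR}=E_p(n)B_p .$$

*Constant term.* By Lemma 4.5, the restriction of $\mathrm{Pol}_p(\mathfrak a)$ to $P$ and $M_\ell$ is
$$\kappa_p|_{Z\cap\ell_p}\cup e\cup\mathrm{Eis}_\ell .$$
The last two factors are inflated from $P/U$. We have $Z\cap\ell_p=\mathcal O_p^\times e_1$. By (5.1), the edge map sends the first factor to the function $1_{\mathcal O_p^\times}\mathrm N^{-n}$. This gives the stated formula. ∎

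### 5.2. Proof at $\infty$

On $X\times\prod(V_\tau\smallsetminus0)$, define an equivariant map to $Y(\mathbb R)$ by
$$s(Q,x)_\tau=\big(x_\tau,\ Q_\tau(x_\tau,\cdot)/Q_\tau(x_\tau,x_\tau)\big).$$
Write $s^*\omega=\kappa_\infty(x)\wedge dx$. For each $x$, the form $\kappa_\infty(x)$ is a closed $(m-d)$-form on $X$. It satisfies $\kappa_\infty(tx)=t^{-d}\kappa_\infty(x)$ for $t>0$.

Let $\vartheta(x)$ be the restriction of $\vartheta$ to $X\times\{x\}$. We first show that
$$\int_{V_{\mathbb R}}\kappa_\infty(x)\wedge\vartheta(-x)\,dx=\omega_X. \tag{5.2}$$

Since $\vartheta(-x)=(-1)^d\vartheta(x)$, the left side is the fibre integral of $s^*\omega\wedge\vartheta$, with the fibre variables written last. Integration against $\vartheta$ is multiplicative over the real places, so it suffices to treat one place. There the result is an invariant form on $X_\tau$. For odd $n$, the space $H^*(\mathfrak{gl}_n,\mathfrak{so}_n)$ of invariant forms injects into $H^*(\mathfrak{gl}_n)$. So we must show that the Lie algebra class of this form is $b$.

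Pull back along $(\gamma,x)\mapsto(\gamma Q_0,\gamma x)$, for a base point $Q_0$. Then $\vartheta$ becomes a cocycle in $\bigwedge^\bullet\mathfrak{gl}_n^*\otimes\Omega_c^\bullet(\mathbb R^n\smallsetminus0)$ that is odd under $x\mapsto-x$. The odd part of $H_c^*(\mathbb R^n\smallsetminus0)$ is $H^n_c$. Hence $\vartheta$ is cohomologous to an $n$-form on $\mathbb R^n\smallsetminus0$ of integral $1$.

The fibre integral is therefore cohomologous to an average of the pullbacks of $\omega_n$ under the orbit maps $\gamma\mapsto\gamma s(Q_0,x)$. Each of these represents $b$. This proves (5.2).

*Definition and coboundary.* For $\phi\in M$, apply the construction (4.1) to the form-valued function $\phi\kappa_\infty$:
$$\sum_{x\in\Lambda\smallsetminus0}\phi(x)\,\kappa_\infty(x)\wedge\vartheta(Q,-x/t)=\theta_t+dt\wedge\eta_t. \tag{5.3}$$
This form is closed and equivariant. Locally on $X$, it vanishes for small $t$.

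By homogeneity, $\theta_t$ and $t\eta_t$ both have the shape $t^{-d}\sum\phi(x)\Psi(x/t)$, with $\Psi$ smooth and compactly supported. By Poisson summation and (5.2), as $t\to\infty$ we have
$$\theta_t=\mu(\phi)\,\omega_X+O(t^{-\infty}),\qquad t\eta_t=\mu(\phi)\,\omega'+O(t^{-\infty}),$$
with all derivatives, for some invariant form $\omega'$. Since $d\eta_t=\partial_t\theta_t$, the form $\omega'$ is closed. The equivariant form
$$\lim_{T\to\infty}\Big(\int_0^T\eta_t\,dt-\mu(\phi)\,\omega'\log T\Big)$$
therefore has differential $\mu(\phi)\omega_X$. Its restriction to $M_0$ defines $\mathrm{Pol}_\infty(\mathfrak a)$, and
$$\partial\,\mathrm{Pol}_\infty(\mathfrak a)=\mathrm N\mathfrak a^{-n}B_\infty .$$

*Constant term.* Let $\phi\in M_\ell$, and let $U'\subset U$ be a lattice fixing $\phi$. We integrate (5.3) over $U'\backslash U_{\mathbb R}$.

Consider first the terms with $x$ in a fixed nonzero coset of $\ell$. After unfolding, their contribution is
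$$\sum_{x\bmod U'}\phi(x)\int_{U'_x\backslash U_{\mathbb R}}\kappa_\infty(x)\wedge\vartheta(Q,-x/t).$$
The abelian group $U_{\mathbb R}$ is transitive on $x+\ell_{\mathbb R}$. So the stabilizer $U'_x$ and the integral depend only on the coset. The remaining sum of the values $\phi(x)$ is a multiple of the integral of $\phi$ over $x+\ell_{\mathfrak q}$, which is zero.

Now let $x=ae_1$. The map $s(\cdot,x)$ is constant on $X'$. So $\kappa_\infty(x)$ is an invariant top-degree form on the first factor of $X=U_{\mathbb R}\times X'$. Its class is given by (5.1).

The form $\vartheta(Q,-x/t)$ is $U_{\mathbb R}$-invariant. In the wedge product with $\kappa_\infty(x)$, we may therefore replace it by its restriction (4.2). Integrating over $t$, we find that the constant term is
$$e(V')\wedge\mathcal E\big(\phi(ae_1)\mathrm N(a)^{-n}\big),$$
as required. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** Let $\mathfrak a$ run over representatives, prime to $p\mathfrak q$, of the $h_F$ ideal classes of $F$. Put
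$$\mathrm{Pol}_v=\sum_{\mathfrak a}\mathrm N\mathfrak a^n\,\mathrm{Pol}_v(\mathfrak a).$$
By Proposition 5.1 and Lemma 2.1,
$$\partial\,\mathrm{Pol}_p=h_FE_p(n)\,\mathcal R_p\,\beta,\qquad\partial\,\mathrm{Pol}_\infty=h_F\,\mathcal R_\infty\,\beta .$$

For each line $\ell$, the ideals $\mathfrak a\mathfrak c$ again run over all ideal classes. By Proposition 5.1, Lemma 4.4 and (1.1), there is a class $\gamma_\ell$ with rational coefficients such that
$$\mathrm{CT}_\ell\,\mathrm{Pol}_p=\zeta_{F,p}(n)\,\gamma_\ell,\qquad\mathrm{CT}_\ell\,\mathrm{Pol}_\infty=\zeta_F(n)\,\gamma_\ell .$$

Fix a field isomorphism $\overline{\mathbb Q}_p\cong\mathbb C$. Our cohomology groups involve no topology, so we may form
$$\Xi=\zeta_F(n)\,\mathrm{Pol}_p-\zeta_{F,p}(n)\,\mathrm{Pol}_\infty .$$
All constant terms of $\Xi$ vanish, and
$$\partial\Xi=h_F\big(\zeta_F(n)E_p(n)\mathcal R_p/\mathcal R_\infty-\zeta_{F,p}(n)\big)B_\infty .$$
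Proposition 3.1 gives
$$\zeta_{F,p}(n)=E_p(n)\,\frac{\zeta_F(n)}{\mathcal R_\infty}\,\mathcal R_p. \tag{6.1}$$

It remains to compare normalizations. By the comparison of the Borel and Beilinson regulators [Bu], we have $\mathrm{reg}_\infty=c_\infty r_\infty$ on $K_{2n-1}(\mathbb R)$, where $c_\infty\in\mathbb R^\times$ depends only on $n$.

Huber and Kings [HK2] prove that the syntomic Chern class corresponds under Lazard's isomorphism to a fixed nonzero rational primitive class of $\mathfrak{gl}_j$. Hence $\mathrm{reg}_p=c\,r_p$, where $c\in\mathbb Q^\times$ depends only on $n$, and not on $p$ or on the field. So (6.1) reads
$$\zeta_{F,p}(n)=(c_\infty/c)^g\,q(F,n)\,E_p(n)\,\mathrm{Reg}_p .$$

Take $F=\mathbb Q$ and $p=3$. In this case Theorem A is known [BBJR]. Moreover $\zeta_{\mathbb Q,3}(n)\ne0$, because the von Staudt–Clausen theorem gives $|\zeta(-k)|_3\ge3$ for every odd $k>0$. Hence $c_\infty=c$, and Theorem A follows for all $F$ and $p$. ∎

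**Proof of Corollary B.** Nickel [Ni] proves the following for a Galois extension $E/K$ of totally real fields, an odd prime $p$ and an odd integer $n>1$. The $p$-adic Beilinson conjecture for the characters of $\mathrm{Gal}(E/K)$, the equivariant Iwasawa main conjecture and Schneider's conjecture together imply the $p$-part of the equivariant Tamagawa number conjecture for $h^0(\operatorname{Spec}E)(n)$.

Take $E=K=F$. The first hypothesis is then Theorem A, and the second is Wiles's theorem [Wi]. For a fixed number field and a fixed prime, Schneider's conjecture holds for all but finitely many twists [Sch, §5 Corollar 4 and §6 Satz 3]. ∎
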